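\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\UU}{\mathcal U}
\newcommand{\FF}{\mathcal F}
\newcommand{\Ex}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title[Heat observability from compact sets of critical size]
{Heat observability from compact sets of critical size, and propagation of
smallness in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

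\begin{document}

\begin{abstract}
We prove that the heat equation on a closed connected Riemannian manifold of
dimension $m\ge2$ is null-controllable, at the optimal cost $e^{C/T}$, from a
compact set of Hausdorff dimension $m-2$ placed in any prescribed open set. The
observation measure has a bounded $H^1$-trace. This removes the full-support
requirement from a theorem of Mukherjee. Without the trace condition the set can
have dimension zero: some compact set of zero $h$-measure satisfies the
Lebeau--Robbiano spectral inequality if and only if
$\liminf_{r\to0}h(r)(\log\frac1r)^m=0$. We also find the dimension above which
every set is an observation set. It is $m-1$ when the solution is observed, and
$m-2$ when its gradient is observed as well. No analyticity is assumed. These
results rest on a Remez inequality for gradients of solutions of
$\dv(A\nabla u)=0$ in $\R^n$, with Lipschitz coefficients, on sets of any
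dimension greater than $n-2$. It answers a question of Logunov and Malinnikova.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

One Carleman estimate is put to two uses in this paper. In the interior, it
restricts the exponential growth of solutions of an elliptic equation, and shows
that a large doubling index can persist through many scales only near a plane of
codimension two. This gives observability from every set above a sharp dimension.
Along a hyperplane, the same estimate shows that an observation set can be
replaced by a union of exponentially small balls at almost no cost. Repeating
the replacement gives compact observation sets of the least possible size.

Let $(X,g)$ be a smooth closed connected Riemannian manifold of dimension
$m\ge2$. Put $H=-\Delta_g$ and, for $\lambda\ge1$, let $V_\lambda$ be the space
of real functions in $\operatorname{Ran}P_{[0,\lambda^2]}(H)$. A finite measure
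$\mu$ has \emph{bounded trace} if $\int v^2\,d\mu\le C\|v\|_{H^1(X)}^2$ for all
smooth $v$. The Hausdorff content $\HH^s_\infty(S)$ is the infimum of
$\sum r_i^s$ over covers of $S$ by balls of radii $r_i$.

Our starting point is the first main theorem of Mukherjee \cite{Muk}. It
constructs a measure with bounded trace, carried by a set of dimension $m-2$,
from which the heat equation is observable with constant
$CT^{-1}(1+\log(T_0/T))^\theta$. That set is dense, so the support is all of
$X$ and the control acts in every open set. Density enters because the
underlying inequality, on a net of mesh $R$, holds only for
$\lambda\lesssim R^{-1}$.

\subsection{Main results}\mbox{}

\head{A. Compact support at the critical dimension.}
The support itself can have dimension $m-2$, and it can be placed anywhere.

\begin{mainthm}[Heat control from a compact set]\label{A}
Let $U\subset X$ be open and nonempty. There are $B,C>0$ and a probability
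measure $\mu$ with bounded trace, whose support is a compact subset of $U$ of
Hausdorff dimension $m-2$, such that
\begin{align}
\|f\|_{L^2(X)}&\le Ce^{B\lambda}\|f\|_{L^2(\mu)}
&&(\lambda\ge1,\ f\in V_\lambda),\label{spec}\\
\|e^{-TH}u_0\|_{L^2(X)}^2&\le Ce^{41B^2/T}\int_0^T\!\!\int_X|e^{-tH}u_0|^2\,d\mu\,dt
&&(T>0,\ u_0\in L^2(X)).\label{heat}
\end{align}
If $U=X$, then $B$ may be any prescribed positive number.
\end{mainthm}

The duality argument of \cite[Theorem 4.14]{Muk} turns \eqref{heat} into null
controllability of $\partial_ty+Hy=v\mu$ at cost $Ce^{21B^2/T}$. The dimension
cannot be lowered under the trace condition, and losses $e^{c\lambda}$ and
$e^{c/T}$ are unavoidable once the support is not $X$ (Remark~\ref{sharp}). This
settles the relation between loss and support. A spectral constant
$O(\Phi(\lambda))$, where $\Phi\ge1$, is compatible with a support of dimension
$m-2$ if $\liminf\lambda^{-1}\log\Phi(\lambda)>0$. Otherwise it forces full
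support, which is the regime of \cite{Muk}.

\head{B. The exact size of the smallest sets.}
For a compact set $K\subset X$, let $\Ex(K)$ be the least $\alpha\in[0,\infty]$
such that
\[
\|f\|_{L^\infty(X)}\le e^{\alpha\lambda}\sup_K|f|\qquad(\lambda\ge1,\ f\in V_\lambda).
\]
Thus $\Ex(K)<\infty$ is the Lebeau--Robbiano spectral inequality \cite{LR,JL}
for $K$. A gauge is a positive nondecreasing function $h$ with $h(0+)=0$, and
$\HH^h$ is the Hausdorff measure formed with the sums $\sum h(r_i)$.

\begin{mainthm}[The critical gauge]\label{B}
Let $h$ be a gauge and let $U\subset X$ be open and nonempty. There is a compact
set $K\subset U$ with $\HH^h(K)=0$ and $\Ex(K)<\infty$ if and only if
\begin{equation}\label{gauge}
\liminf_{r\to0}h(r)\bigl(\log\tfrac1r\bigr)^m=0 .
\end{equation}
If \eqref{gauge} holds and $U=X$, then $\Ex(K)$ can be made arbitrarily small.
\end{mainthm}

In particular, every ball contains a compact set of dimension zero from which
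the heat equation is observable in the supremum norm with constant $Ce^{C/T}$
(Lemma~\ref{tele}). Green, Le Balc'h, Martin and Orsoni \cite{GLMO} obtained
zero-dimensional observation sets on cubes by taking Cartesian products. The
gauge $(\log\frac1r)^{-m}$ is the one found by Labutin \cite{Lab} for pluripolar
subsets of $\mathbb C^m$, although no complex structure is available here.

\head{C. Observation from arbitrary sets.}
Theorems~\ref{A} and \ref{B} concern specially built sets. The next result
needs only a lower bound on the dimension.

\begin{mainthm}[Sharp dimension thresholds]\label{C}
Let $\mu$ be a finite Borel measure on $X$.
\begin{enumerate}
\item[(i)] For $s>m-1$ there is $C=C(X,g,s)$ such that, if $S\subset X$ and
$\HH^s_\infty(S)\ge\kappa$ with $0<\kappa\le1$, then
$\|f\|_{L^\infty(X)}\le(C/\kappa)^{C\lambda}\sup_S|f|$ for all $\lambda\ge1$ and
$f\in V_\lambda$.
\item[(ii)] If $\mu$ is not carried by a set of dimension at most $m-1$, then
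\eqref{spec} and \eqref{heat} hold for some $B,C>0$.
\item[(iii)] If $\mu$ is not carried by a set of dimension at most $m-2$, then
there is $C>0$ such that, for all $T>0$ and $u_0\in L^2(X)$,
\[
\|e^{-TH}u_0\|_{L^2(X)}^2\le Ce^{C/T}\int_0^T\!\!\int_X
\bigl(|e^{-tH}u_0|^2+|\nabla e^{-tH}u_0|^2\bigr)\,d\mu\,dt .
\]
\end{enumerate}
\end{mainthm}

By Frostman's lemma, applied to the closure, (ii) and (iii) give observability
in the supremum norm from every set of dimension greater than $m-1$ and $m-2$,
respectively. The eigenfunctions $\sin x_1$ and $\sin x_1\sin x_2$ of a flat
torus show that both thresholds are sharp. The proofs of (i) and (ii) use only
that $g$ is Lipschitz. For such metrics Burq and Moyano \cite{BM} required
$s>m-c$, with a small constant $c>0$. The range $s>m-1$ was known for flat and
analytic metrics \cite{GLMO}. Part (iii) gives, on closed manifolds, the
codimension-two statement asked about in \cite[Section 1.2]{GLMO}. We also
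prove a counterpart of the one-scale inequality of \cite{Muk} that holds at all
energies (Proposition~\ref{thick}).

\head{D. Propagation of smallness for gradients.}
The preceding theorems depend on a local result.

\begin{mainthm}[Remez inequality above dimension $n-2$]\label{D}
Let $n\ge2$, $0<\delta\le2$ and $\Lambda\ge1$. Let $A$ be a symmetric matrix
function on $B_2\subset\R^n$ with $\Lambda^{-1}I\le A\le\Lambda I$ and
$\operatorname{Lip}A\le\Lambda$. Let $u$ be a nonconstant weak solution of
$\dv(A\nabla u)=0$ with bounded gradient, and put
$N=\log(\sup_{B_2}|\nabla u|/\sup_{B_1}|\nabla u|)$. There is
$C=C(n,\delta,\Lambda)$ such that, if $S\subset B_1$ and
$\HH^{n-2+\delta}_\infty(S)\ge\kappa>0$, then
\begin{equation}\label{remez}
\sup_{B_1}|\nabla u|\le(C/\kappa)^{C(1+N)}\sup_S|\nabla u| .
\end{equation}
\end{mainthm}

Inserting the definition of $N$ and rearranging gives
\begin{equation}\label{threeset}
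\sup_{B_1}|\nabla u|\le e\Bigl(\sup_S|\nabla u|\Bigr)^{\gamma}
\Bigl(\sup_{B_2}|\nabla u|\Bigr)^{1-\gamma},
\qquad \gamma^{-1}=1+C\log(C/\kappa).
\end{equation}
Logunov and Malinnikova \cite{LM} proved such an inequality for dimensions above
$n-1-c_n$, and their Question~1 asks whether $n-2$ is the true threshold. Foster
and Gallegos \cite{FG} answered it for harmonic functions, building on
Malinnikova's theorem for subsets of a hyperplane \cite{Mal}. They left
nonanalytic coefficients open, even in the $C^\infty$ case. For $n=2$ see
\cite{Zhu}.

The main new step is Lemma~\ref{cone}. Logunov's simplex lemma \cite{Log}
confines the points of nearly maximal doubling index to a neighbourhood of a
hyperplane. The cone splitting of Cheeger, Naber and Valtorta \cite{CNV} reaches
codimension two, with constants depending on the index. We reach codimension two
with constants independent of the index.

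\section{Growth profiles of solutions}

\subsection{Standard estimates}
In this section and the next, $u$ is a nonconstant weak solution of
$Pu:=\dv(A\nabla u)=0$ in a ball $\Omega\subset\R^n$, with $A$ as in
Theorem~\ref{D}. For $0<\ell\le\frac12$ we write $u\in\UU_\ell(\Omega)$ if
$\|A-I\|_\infty+\operatorname{Lip}A\le\ell$. The rescalings $u(x+r\,\cdot)$ with
$r\le1$ preserve this condition. Set
\[
G(x,r)=\sup_{B(x,r)}|\nabla u|,\qquad D(x,r)=\fint_{B(x,r)}|\nabla u|^2,\qquad
N(x,r)=\log\frac{D(x,2r)}{D(x,r)} .
\]
By unique continuation, $G$ and $D$ are positive. We use three known facts.

First, $u\in H^2_{\rm loc}$, and for $r\le1$ and every constant $c$,
\begin{equation}\label{int}
\begin{gathered}
G(x,r/2)^2+r[\nabla u]^2_{C^{1/2}(B(x,r/2))}\le CD(x,r),\\
G(x,r/2)^2\le Cr^{-2}\fint_{B(x,r)}|u-c|^2 ;
\end{gathered}
\end{equation}
see \cite[Chapter 8]{GT}. Consequently, if $u_j\in\UU_{\ell_j}$, $\ell_j\to0$, and
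the gradients are locally bounded in $L^2$, then along a subsequence they
converge locally uniformly to the gradient of a harmonic function.

Second, let $0<\rho\le r\le1$ and $B(x,4r)\subset\Omega$, and put
$\omega(r)=\sup_{B(x,r)}|u-u(x)|$. Almost monotonicity of the doubling index
(\cite{GL}; see \cite[Section 2.3]{LM}) states that
$\log\frac{\omega(2\rho)}{\omega(\rho)}\le C+C\log\frac{\omega(4r)}{\omega(2r)}$.
Since $\omega(r)\le rG(x,r)\le C\omega(2r)$, it follows that
\begin{equation}\label{mono}
\log\frac{G(x,2\rho)}{G(x,\rho)}\le C+C\log\frac{G(x,4r)}{G(x,r)} .
\end{equation}
The cases $\rho=r/2$ and $\rho=r/4$ give the three-ball inequality
\begin{equation}\label{three}
G(x,r)\le CG(x,r/4)^{\gamma_0}G(x,4r)^{1-\gamma_0},\qquad 0<\gamma_0<1 .
\end{equation}

Third, if $u$ is harmonic, orthogonality of spherical harmonics gives
\begin{equation}\label{series}
D(x,r)=\sum_{d\ge0}a_dr^{2d},\qquad a_d\ge0,
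\end{equation}
where $a_d=0$ exactly when the Taylor series of $\nabla u$ at $x$ has no term of
degree $d$. In particular, $N(x,r)$ is then nondecreasing in $r$.

\subsection{A Carleman estimate}
For a smooth function $\psi$ with $\nabla\psi(x)\ne0$, define
\[
\FF\psi(x)=\max\bigl\{\tr_\Pi D^2\psi(x):\ \Pi\text{ is a two-dimensional subspace
containing }\nabla\psi(x)\bigr\}.
\]
The inequality $\FF\psi<0$ is H\"ormander's condition \cite[Chapter VIII]{Hor} for
the weight $e^{-\tau\psi}$. We recall the proof of the resulting estimate, because
we need both uniformity in $A$ and the last term on the left of \eqref{carl}.

\begin{lemma}[Carleman estimate]\label{carleman}
Suppose $\nabla\psi(0)\ne0$ and $\FF\psi(0)<0$. There are $\rho,\ell,C,\tau_0>0$,
depending only on $\psi$, with the following property. Let
$\|A-I\|_\infty+\operatorname{Lip}A\le\ell$ on $B_\rho$, let $\tau\ge\tau_0$, and let
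$v\in H^2$ have compact support in $B_\rho$. Put $w=e^{-\tau\psi}v$ and
$b=A\nabla\psi$. Then, in $L^2$ norms,
\begin{equation}\label{carl}
\tau^3\|w\|^2+\tau\|\nabla w\|^2+\tau^2\|b\cdot\nabla w\|^2\le C\|e^{-\tau\psi}Pv\|^2 .
\end{equation}
If $v$ is smooth and vanishes on $\{y_n=0\}$, the same holds with all norms taken
over $\{y_n>0\}$ and with $C\tau\int_{\{y_n=0\}}|\nabla w|^2$ added on the right.
\end{lemma}

\begin{proof}
We may assume that $v$ is smooth. With $q=b\cdot\nabla\psi$,
\[
e^{-\tau\psi}Pv=L_1+L_2+\tau(P\psi)w,\qquad L_1=Pw+\tau^2qw,\quad L_2=2\tau\,b\cdot\nabla w .
\]
Integration by parts gives
\[
(L_1,L_2)=\tau\int\bigl[\partial_l(b^la^{ik})-2a^{il}\partial_lb^k\bigr]
\partial_iw\,\partial_kw-\tau^3\int\dv(qb)\,w^2 .
\]
Put $p=\nabla\psi(0)$, $Q=D^2\psi(0)$ and $J=\tau\|\nabla w\|^2+\tau^3\|w\|^2$. By
hypothesis there is $\beta\in\R$ with $Q(\xi,\xi)<\beta<-Q(p,p)/|p|^2$ for all unit
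vectors $\xi\perp p$. Replacing the coefficients by their values at $0$ for $A=I$,
we obtain
\begin{multline*}
(L_1,L_2)+(\tr Q-2\beta)\tau(L_1,w)\\
=2\tau\int\bigl[\beta|\nabla w|^2-Q(\nabla w,\nabla w)\bigr]
-2\tau^3\bigl[Q(p,p)+\beta|p|^2\bigr]\|w\|^2+O\bigl((\rho+\ell)J\bigr).
\end{multline*}
The form $\beta|\zeta|^2-Q(\zeta,\zeta)+C(p\cdot\zeta)^2$ is positive definite for
large $C$. Hence, for small $\rho$ and $\ell$ and large $\tau$,
\[
cJ\le(L_1,L_2)+C\tau|(L_1,w)|+C\tau\|b\cdot\nabla w\|^2
\le(L_1,L_2)+\tfrac14\|L_1\|^2+\tfrac14\|L_2\|^2+C\tau^2\|w\|^2 .
\]
Thus $cJ+\frac12\|L_2\|^2\le\|L_1+L_2\|^2$ for large $\tau$, and the term
$\tau(P\psi)w$ is absorbed. On the half-space, boundary terms containing $w$
vanish. The remaining ones come from $(Pw,L_2)$ and are bounded by
$C\tau\int_{\{y_n=0\}}|\nabla w|^2$.
\end{proof}

\subsection{Profiles}
Call an upper semicontinuous function $\phi:\Omega\to[-\infty,\infty)$ a
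\emph{profile} if $\FF\psi(x)\ge0$ whenever $\psi$ is smooth near $x$,
$\nabla\psi(x)\ne0$, and $\phi-\psi$ has a finite local maximum at $x$. Profiles are
preserved by adding constants and by multiplying by positive constants. They
arise as upper relaxed limits in the sense of Barles and Perthame \cite{BP}.

\begin{lemma}[Limits are profiles]\label{limit}
Let $u_j\in\UU_{\ell_j}(\Omega_j)$, where $\ell_j\to0$ and the balls $\Omega_j$
increase to $\Omega$. Let $\nu_j\to\infty$, and suppose that the functions
$\phi_j=\nu_j^{-1}\log|\nabla u_j|^2$ are locally uniformly bounded above. Then
\[
\phi(x)=\limsup_{j\to\infty,\ y\to x}\phi_j(y)
\]
is a profile on $\Omega$. If $x_j\to x$ and $B(x_j,r)\subset\Omega_j$, then
\begin{equation}\label{sandwich}
\sup_{B(x,r)}\phi\le\limsup_{j\to\infty}\nu_j^{-1}\log D_j(x_j,r)\le\max_{\overline B(x,r)}\phi,
\end{equation}
where the second inequality assumes $\overline B(x,r)\subset\Omega$.
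\end{lemma}

\begin{proof}
The first inequality follows from \eqref{int} on small balls inside $B(x,r)$, and
the second from the definition of $\phi$.

Suppose that $\phi\le\psi$ near $0$, $\phi(0)=\psi(0)$, $\nabla\psi(0)\ne0$ and
$\FF\psi(0)<0$. Put $\tau=\nu_j/2$. Choose local coordinates, one of which is $\psi$,
and a small closed coordinate cube centred at $0$. On this cube
$|\nabla u_j|\le e^{\tau(\psi+o(1))}$ uniformly as $j\to\infty$. Let $c_j$ be the value
of $u_j$ at a point of the face where $\psi$ is least. Along coordinate segments
starting from that point $\psi$ is nondecreasing, so also
$|u_j-c_j|\le e^{\tau(\psi+o(1))}$ on the cube.

Let $\tilde\psi=\psi+\eta|y|^2$, with $\eta>0$ so small that $\FF\tilde\psi(0)<0$. Take
$\rho$ as in Lemma~\ref{carleman} for $\tilde\psi$, with $B_\rho$ inside the cube. Apply
\eqref{carl} to $v=\chi(u_j-c_j)$, where $\chi\in C_c^\infty(B_\rho)$ equals $1$ on
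$B_{\rho/2}$. Since $Pv$ vanishes on $B_{\rho/2}$,
\[
\|e^{-\tau\tilde\psi}\nabla u_j\|_{L^2(B_{\rho/2})}\le e^{-\tau(\eta\rho^2/4-o(1))}.
\]
By \eqref{sandwich}, $\phi(0)\le\sup_{B_r}\tilde\psi-\eta\rho^2/4$ for every $r<\rho/2$.
Letting $r\to0$ contradicts $\phi(0)=\psi(0)$.
\end{proof}

For a profile $\phi$, write $M_x(t)=\max_{\overline B(x,e^t)}\phi$.

\begin{lemma}[Three circles]\label{convex}
Let $t_1<t_2<t_3$ and $\overline B(x,e^{t_3})\subset\Omega$. An increasing affine
function that majorises $M_x$ at $t_1$ and $t_3$ also majorises it at $t_2$. In
particular, $M_x$ is convex if it is finite.
\end{lemma}

\begin{proof}
Otherwise, adding a small multiple of $(t-t_1)(t_3-t)$ gives a function $F$ with
$F'>0$ and $F''<0$ on $[t_1,t_3]$, with $F\ge M_x$ at the endpoints and
$F(t_2)<M_x(t_2)$. Put $\psi(y)=F(\log|y-x|)$. Then $\phi-\psi$ has a positive maximum
in the interior of the annulus $e^{t_1}\le|y-x|\le e^{t_3}$. But
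$\FF\psi=F''/|y-x|^2<0$ there.
\end{proof}

\begin{lemma}[Cone splitting for profiles]\label{cone}
Let $\phi$ be a profile on $\R^n$. If $M_{x_i}(t)=t+c_i$ for all $t\in\R$ and
$i=0,\dots,n-1$, then $x_0,\dots,x_{n-1}$ are affinely dependent.
\end{lemma}

\begin{proof}
Suppose that they are independent. We may assume that $c_0=\max c_i=0$, that
$x_0=0$, and that $x_1,\dots,x_{n-1}$ span $\{y_n=0\}$. Then $\phi(y)\le\log|y-x_i|$ for
every $i$. Since $M_0(t)=t$, the contact set
\[
\Gamma=\{y\ne0:\phi(y)=\log|y|\}
\]
meets every sphere centred at $0$. It is closed in $\R^n\setminus\{0\}$. On $\Gamma$ we
have $|y|\le|y-x_i|$, that is, $2y\cdot x_i\le|x_i|^2$.

Write $\theta=y/|y|=(\theta',\theta_n)$ and $l(\theta)=-\sum_i\theta\cdot x_i$. By linear
independence there is $\eta>0$ such that
\begin{equation}\label{wedge}
l(\theta)\ge\sum_i|\theta\cdot x_i|-\frac C{|y|}\ge4\eta|\theta'|-\frac C{|y|}\qquad(y\in\Gamma).
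\end{equation}
For a parameter $T$, define
\[
W(y)=-l(\theta)-\eta\theta_n^2-\tfrac\eta4(\log|y|-T)^2 .
\]
Let $\Pi$ be a two-dimensional subspace containing $y\in\Gamma$, with orthonormal
basis $\theta,\xi$. Then $\xi_n^2\le1-\theta_n^2=|\theta'|^2$. Computing the Laplacian of
$W|_\Pi$ in polar coordinates and using \eqref{wedge} gives
\begin{equation}\label{subh}
\begin{aligned}
|y|^2\tr_\Pi D^2W(y)&=l(\theta)+2\eta(\theta_n^2-\xi_n^2)-\tfrac\eta2\\
&\ge4\eta|\theta'|-\frac C{|y|}+2\eta(1-2|\theta'|^2)-\tfrac\eta2\ \ge\ \eta,
\end{aligned}
\end{equation}
provided $|y|$ is large. Let $\Sigma=\{|\log|y|-T|\le L\}$, where
$\eta L^2/4>2\max|l|+\eta$. The values of $W$ on $\{|y|=e^T\}$ exceed all its values on
$\partial\Sigma$. Hence every maximum point of $W$ on $\Gamma\cap\Sigma$ is interior to
$\Sigma$. Fix $T$ so large that \eqref{subh} holds on $\Gamma\cap\Sigma$.

Put $\psi_\eps=\log|y|-\eps W$, and let $y_\eps$ maximise $\phi-\psi_\eps$ on $\Sigma$. For
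$z\in\Gamma\cap\Sigma$,
\[
\bigl(\phi(y_\eps)-\log|y_\eps|\bigr)+\eps W(y_\eps)\ge\eps W(z),
\]
and the first term is nonpositive. So this term tends to $0$, and
$W(y_\eps)\ge W(z)$. By upper semicontinuity, along a sequence $\eps\downarrow0$ the
points $y_\eps$ converge to a maximum point $y_*$ of $W$ on $\Gamma\cap\Sigma$. In
particular, $y_\eps$ is eventually interior. Since $\phi$ is a profile, there are
planes $\Pi_\eps\ni\nabla\psi_\eps(y_\eps)$ with $\tr_{\Pi_\eps}D^2\psi_\eps(y_\eps)\ge0$.

For every plane, $\tr_\Pi D^2\log|y|=2|\pi^\perp\nabla\log|y||^2$, where $\pi^\perp$ is the
projection onto $\Pi^\perp$. For $\Pi_\eps$ at $y_\eps$ this equals
$2\eps^2|\pi^\perp\nabla W|^2$. Therefore $\tr_{\Pi_\eps}D^2W(y_\eps)\le C\eps$. A limit plane
$\Pi$ contains $y_*$ and satisfies $\tr_\Pi D^2W(y_*)\le0$, contrary to \eqref{subh}.
\end{proof}

\section{Propagation of smallness in codimension two}

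\subsection{Estimates uniform in the doubling index}
We argue by compactness. A sequence with bounded indices converges to a harmonic
function, while a sequence with unbounded indices produces a profile.

\begin{lemma}[Three consequences of compactness]\label{compact}
There is $\nu_0=\nu_0(n)\in(0,1)$ with the following properties.
\begin{enumerate}
\item[(i)] If $u\in\UU_{\nu_0/2}(B_2)$ and $N(0,1)<\nu_0$, then
$|\nabla u(0)|^2\ge\frac12D(0,1)$.
\item[(ii)] For every $\eps>0$ there is $\ell>0$ such that, if $u\in\UU_\ell(B_4)$,
$D(0,4)<\infty$ and $N(0,1)\ge\nu_0$, then $N(0,1)\le e^\eps N(0,2)$.
\item[(iii)] For every $\sigma>0$ there is an integer $J\ge2$ such that, for
$u\in\UU_{1/J}(B_{2^{J+2}})$, the points $x\in\overline B_1$ satisfying
\[
N(x,2^k)\ge\nu_0,\qquad|\log N(x,2^k)-\log N(x,1)|\le1/J\qquad(k\in\mathbb Z,\ |k|\le J)
\]
lie within distance $\sigma$ of an affine subspace of dimension $n-2$.
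\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take counterexamples with $\nu_0\to0$ and $D_j(0,1)=1$. A harmonic limit has
$D(0,2)\le D(0,1)=1$. By \eqref{series} its gradient is a constant unit vector, which
contradicts $|\nabla u_j(0)|^2<\frac12$.

(ii) Take counterexamples with $\ell_j\to0$. Put $\nu_j=N_j(0,1)$ and normalise
$D_j(0,2)=1$. Then $D_j(0,1)=e^{-\nu_j}$ and $D_j(0,4)\le\exp(e^{-\eps}\nu_j)$. If a
subsequence of $\nu_j$ is bounded, a harmonic limit has $N(0,2)<N(0,1)$, contrary to
\eqref{series}. Otherwise Lemma~\ref{limit} gives a profile with $\phi\le-1$ on $B_1$,
$\phi\le e^{-\eps}$ on $B_4$, and $\max_{\overline B_2}\phi\ge0$. Lemma~\ref{convex}, with
radii tending to $1,2,4$, gives $0\le(e^{-\eps}-1)/2$, which is false.

(iii) Take counterexamples $u_j$ with $J=j\to\infty$. Among the points in question
choose $x_{j,0},\dots,x_{j,n-1}$, each at distance at least $\sigma$ from the affine
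span of its predecessors. We pass to subsequences freely. Thus $x_{j,i}\to x_i$, and
the limits are affinely independent. Put $\nu_j=\max_iN_j(x_{j,i},1)$ and normalise
$D_j(x_{j,0},1)=1$. For each fixed $k\in\mathbb Z$,
\begin{equation}\label{affine}
\log D_j(x_{j,i},2^k)=\log D_j(x_{j,i},1)+kN_j(x_{j,i},1)+o(\nu_j).
\end{equation}

Suppose that $\nu_j$ is bounded. The limit $u$ is entire, harmonic and nonconstant,
and $N(x_i,2^k)$ is positive and independent of $k$. By the equality case of
Cauchy--Schwarz, the series \eqref{series} at $x_i$ has a single term, of positive
degree. So $\nabla u$ is a polynomial of some degree $d\ge1$, homogeneous about each
$x_i$. Euler's identity $D^2u(y)(y-x_i)=d\,\nabla u(y)$ shows that $D^2u$ annihilates
every $x_i-x_0$. A symmetric traceless matrix of rank at most one is zero. Hence
$\nabla u$ is constant, a contradiction.

Suppose that $\nu_j\to\infty$. For $k\ge1$ and all $i,i'$, inclusion of balls gives
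$D_j(x_{j,i},2^k)\le2^nD_j(x_{j,i'},2^{k+1})$. With \eqref{affine}, this lets us assume
that
\[
\nu_j^{-1}\log D_j(x_{j,i},2^k)\to s_ik+c_i,\qquad\max_is_i=1,\quad c_i\in\R .
\]
The same inclusion, for large $k$, forces $s_i=1$ for all $i$. Lemma~\ref{limit} gives
a profile on $\R^n$ with
\[
\sup_{B(x_i,2^k)}\phi\le k+c_i\le M_{x_i}(k\log2)\qquad(k\in\mathbb Z).
\]
So $M_{x_i}$ is finite, and therefore convex and continuous. It follows that
$M_{x_i}(k\log2)=k+c_i$, and by convexity $M_{x_i}(t)=t/\log2+c_i$ for all $t$. This
contradicts Lemma~\ref{cone} for the profile $(\log2)\phi$.
\end{proof}

\subsection{Decay of the index outside a small set}
The covering in the next proof follows the quantitative stratification of
\cite{CNV}. Write $N_j(x)=N(x,2^{-j})$ and $N_*(x)=\max\{1,\sup_{j\ge0}N_j(x)\}$.

\begin{proposition}[Pointwise lower bound]\label{core}
There are $\ell,C>0$, depending only on $n$ and $\delta$, such that, for
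$u\in\UU_\ell(B_4)$ and every integer $k_0\ge1$,
\[
|\nabla u(x)|^2\ge e^{-Ck_0N_*(x)}D(x,1)
\]
for all $x\in B_1$ outside a set of $(n-2+\delta)$-content at most $2^{1-k_0}$.
\end{proposition}

\begin{proof}
For $0<\sigma<1$, a subset of a ball of radius $r$ can be covered by $C_0\sigma^{-n}$
balls of radius $\sigma r$ centred in the subset, where $C_0=C_0(n)$. If it lies within
$\sigma r$ of an $(n-2)$-plane, then $C_0\sigma^{2-n}$ balls suffice. Put $\eta=\delta/4$,
and fix $\sigma=2^{-p}$, $p\in\mathbb N$, with $2C_0\sigma^{\delta/2}\le\frac12$. Take $J$ from
Lemma~\ref{compact}(iii) and put $\eps=\eta/(8pJ^2)$. Choose $\ell$ so that all three
parts of that lemma apply.

Let $j(x)\in[0,\infty]$ be the first index with $N_j(x)<\nu_0$. By
Lemma~\ref{compact}(ii), the sequence
\[
b_j=\log N_j(x)-\eps j\qquad(0\le j<j(x))
\]
is nonincreasing. Call $x$ \emph{pinched at generation $i$} if $pi\ge J+2$,
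$pi+J<j(x)$, and $|\log N_j(x)-\log N_{pi}(x)|\le1/J$ for $|j-pi|\le J$. Let $Z_k$ be the
set of points of $B_1$ that are pinched at no fewer than $(1-\eta)k$ of the
generations $0,\dots,k-1$.

Fix the set of pinched generations, which can be done in at most $2^k$ ways, and
cover the corresponding points successively by balls of radii
$\sigma,\sigma^2,\dots,\sigma^k$. By Lemma~\ref{compact}(iii), a pinched generation
multiplies the number of balls by at most $C_0\sigma^{2-n}$. Any other generation
multiplies it by at most $C_0\sigma^{-n}$. Hence
\[
\HH^{n-2+\delta}_\infty(Z_k)\le(2C_0)^k\sigma^{-(n-2)k-2\eta k}\sigma^{(n-2+\delta)k}\le2^{-k}.
\]
The exceptional set will be $\bigcup_{k\ge k_0}Z_k$.

Let $x$ lie outside it, and let $k\ge k_0$ satisfy $pk+J<j(x)$. For at least
$\eta k-J-2$ generations $i<k$, we have $pi\ge J+2$ and the oscillation condition
fails. For each of them, $b_{pi-J}-b_{pi+J}\ge1/J-\eps J\ge1/(2J)$. Each step
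$[j,j+1]$ lies in at most $2J$ of the intervals $[pi-J,pi+J]$, so
\[
b_0-b_{pk+J}\ge\frac{\eta k-J-2}{4J^2}.
\]
If $pk+J\le j<p(k+1)+J$ and $j<j(x)$, the choice of $\eps$ now gives
\[
\log N_j(x)\le\log N_0(x)-\frac{\eta k}{8J^2}+C .
\]
Thus $N_j(x)\le Ce^{-cj}N_*(x)$ for $pk_0+J\le j<j(x)$. In particular $j(x)<\infty$, and
\[
\log\frac{D(x,1)}{D(x,2^{-j(x)})}=\sum_{j=1}^{j(x)}N_j(x)\le Ck_0N_*(x).
\]
Lemma~\ref{compact}(i), applied at radius $2^{-j(x)}$, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
Normalise $\sup_{B_2}|\nabla u|=1$. Applying \eqref{three} along a chain of balls gives
$G(x,1/4)\ge e^{-C(1+N)}$ for all $x\in B_1$. Then \eqref{mono} gives
\begin{equation}\label{dbl}
G(x,2\rho)\le e^{C(1+N)}G(x,\rho)\qquad(x\in B_1,\ \rho\le1/4).
\end{equation}
For $r_0=r_0(n,\delta,\Lambda)$ small and $x_0\in B_1$, the function
$\tilde u(y)=u(x_0+r_0A(x_0)^{1/2}y)$ belongs to $\UU_\ell(B_4)$. Boundedly many of the
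ellipsoids $x_0+r_0A(x_0)^{1/2}B_1$ cover $B_1$. For one of them, the preimage
$\tilde S\subset B_1$ of $S$ has content at least $c\kappa$. At each $y\in\tilde S$,
\eqref{int} and \eqref{dbl} show that $\tilde u$ satisfies $N_*(y)\le C(1+N)$ and
$D(y,1)\ge e^{-C(1+N)}$. Choose the least $k_0\ge1$ with $2^{1-k_0}<c\kappa$. Some point
of $\tilde S$ is then not exceptional in Proposition~\ref{core}, and \eqref{remez}
follows.
\end{proof}

\section{Observation from arbitrary sets}

In local coordinates, a harmonic function on $X\times\R$ solves $\dv(A\nabla u)=0$ with
$n=m+1$ and $A=\sqrt{\det g}\,\operatorname{diag}(g^{-1},1)$. As in \cite{JL}, the
\emph{harmonic extension} of $f\in V_\lambda$ is
\begin{equation}\label{ext}
u(\cdot,t)=\frac{\sinh(t\sqrt H)}{\sqrt H}f=\sum_{l\ge0}\frac{t^{2l+1}}{(2l+1)!}H^lf .
\end{equation}
It is odd in $t$, and $|\nabla u|=|f|$ on $\{t=0\}$. The spectral theorem and \eqref{int}
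give
\begin{equation}\label{growth}
\|\nabla u(\cdot,t)\|_{2}\le e^{\lambda|t|}\|f\|_2,\qquad
\sup_{X\times[-1,1]}|\nabla u|\le Ce^{2\lambda}\|f\|_\infty .
\end{equation}

\begin{lemma}[Global propagation]\label{global}
Let $s>m-1$ and $0<\kappa\le1$. Let $u$ be harmonic near $X\times[-1,1]$, and let
$S\subset X\times[-\frac12,\frac12]$ satisfy $\HH^s_\infty(S)\ge\kappa$. Then, with
$\gamma^{-1}=C\log(C/\kappa)$ and $C=C(X,g,s)$,
\[
\sup_{X\times\{0\}}|\nabla u|\le C\Bigl(\sup_S|\nabla u|\Bigr)^\gamma
\Bigl(\sup_{X\times[-1,1]}|\nabla u|\Bigr)^{1-\gamma}.
\]
\end{lemma}

\begin{proof}
Cover $X\times[-\frac12,\frac12]$ by finitely many coordinate balls whose doubles lie in
$X\times(-1,1)$. One of them meets $S$ in a set of content at least $c\kappa$. Apply
\eqref{threeset} there, with $\delta=s-m+1$. Since $X$ is connected, a bounded number of
applications of \eqref{three} reaches every point of $X\times\{0\}$.
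\end{proof}

The passage to the heat equation uses Miller's telescoping argument \cite{Mil}. Let
$\|\cdot\|_*$ be a continuous seminorm on $C^1(X)$. Write $w(t)=e^{-tH}u_0$ and
$I(\tau)=\int_0^\tau\|w(t)\|_*^2\,dt$.

\begin{lemma}[Telescoping]\label{tele}
The following hold for all $T>0$ and $u_0\in L^2(X)$.
\begin{enumerate}
\item[(i)] Suppose that $\|\cdot\|_*\le C\|\cdot\|_\infty$, and that
$\|f\|_2\le Ce^{B\lambda}\|f\|_*$ on every $V_\lambda$, where $B>0$. Then
$\|w(T)\|_2^2\le C'e^{41B^2/T}I(T)$.
\item[(ii)] Suppose that $0<\gamma<1$ and
$\|w(\tau)\|_2^2\le e^{C/\tau}I(\tau)^\gamma\|u_0\|_2^{2-2\gamma}$ for all data and all
$\tau\le1$. Then $\|w(T)\|_2^2\le C'e^{C'/T}I(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $0<q<1$, $\varphi(0+)=0$, and, for all data and all $\tau\le T_1$,
\begin{equation}\label{step}
\varphi(\tau)\|w(\tau)\|_2^2-\varphi(q\tau)\|u_0\|_2^2\le I(\tau).
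\end{equation}
Applying this on the intervals $[q^{k+1}T,q^kT]$ and summing gives
$\varphi((1-q)T)\|w(T)\|_2^2\le I(T)$ for $T\le T_1$. Larger $T$ follow because
$\|w(t)\|_2$ is nonincreasing.

In (i), split $w(t)$ at frequency $\lambda$. Since
$\|e^{-tH}\|_{L^2\to L^\infty}\le Ct^{-m/4}$ for $t\le1$, we have, for
$\tau/2\le t\le\tau\le1$,
\[
\|w(\tau)\|_2^2\le\|w(t)\|_2^2\le Ce^{2B\lambda}
\bigl(\|w(t)\|_*^2+\tau^{-m/2}e^{-\lambda^2\tau/2}\|u_0\|_2^2\bigr).
\]
Take $\lambda=10B/\tau$ and average in $t$. With $\varphi(\tau)=c\tau e^{-20B^2/\tau}$,
\[
\varphi(\tau)\|w(\tau)\|_2^2\le I(\tau)+\tau^{1-m/2}e^{-50B^2/\tau}\|u_0\|_2^2 .
\]
For small $\tau$ this is \eqref{step} with $q=\frac12$. In (ii), take
$\varphi(\tau)=e^{-2C/(\gamma\tau)}$ and $q=(1-\gamma)/(1-\gamma/2)$. Then
$\varphi(\tau)\|w(\tau)\|_2^2\le I(\tau)^\gamma(\varphi(q\tau)\|u_0\|_2^2)^{1-\gamma}$, which
implies \eqref{step}.
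\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Lemma~\ref{global}, applied to \eqref{ext} and $S\times\{0\}$, together with
\eqref{growth}, gives $\|f\|_\infty\le(Ce^{2\lambda})^{1/\gamma}\sup_S|f|$. This is (i).

Suppose that $\mu$ is not carried by a set of dimension at most $d$. Then there are
$s>d$ and $\eta,\kappa>0$ such that, for Borel sets $S$,
\begin{equation}\label{large}
\mu(X\setminus S)\le\eta\quad\Longrightarrow\quad\HH^s_\infty(S)\ge\kappa .
\end{equation}
Otherwise there would be sets $S_k$ with $\mu(X\setminus S_k)\le2^{-k}$ and
$\HH^{d+1/k}_\infty(S_k)\le2^{-k}$, and $\liminf S_k$ would be a carrier of dimension at
most $d$. By Chebyshev's inequality, \eqref{large} applies to
$S=\{|f|\le\eta^{-1/2}\|f\|_{L^2(\mu)}\}$. For $d=m-1$, part (i) and Lemma~\ref{tele}(i)
now prove (ii).

For (iii) we pass from the heat equation to an elliptic equation by analyticity in
time, an idea going back to Landis and Oleinik \cite{LO}. Let
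$\|v\|_*^2=\int(|v|^2+|\nabla v|^2)\,d\mu$, and fix $\tau\le1$ and real $u_0$. On the disc
$|z-\tau/2|<\tau/4$, the function $w(z)=e^{-zH}u_0$ is holomorphic, and by Sobolev
embedding $\|w(z)\|_{C^1}\le M:=C\tau^{-m-1}\|u_0\|_2$. Also
$\|w(t)\|_*^2\le8I(\tau)/\tau$ on at least half of the interval $|t-\tau/2|<\tau/8$. The
modulus of a holomorphic function on a disc is the norm of the gradient of a harmonic
function. So \eqref{threeset}, with $n=2$ and $\delta=1$, applies to each linear
functional of $w(z)$ that is bounded by $\|\cdot\|_*$. For an absolute
$\gamma\in(0,1)$ it gives
\[
\|w(z)\|_*\le E:=C\tau^{-m-1}I(\tau)^{\gamma/2}\|u_0\|_2^{1-\gamma}\qquad(|z-\tau/2|<\tau/8).
\]
Put $f=w(\tau/2)$. Cauchy's estimates give $\|H^lf\|_*\le l!\,(8/\tau)^lE$ and
$\|H^lf\|_{C^1}\le l!\,(8/\tau)^lM$. Since $l!/(2l)!\le1/l!$, the series in \eqref{ext}
defines a harmonic function $u$ on $X\times\R$. For $|t|\le1$,
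\[
|\nabla u(x,t)|\le\Theta(x):=\sum_{l\ge0}\frac{|H^lf(x)|+|\nabla H^lf(x)|}{(2l)!},
\]
where $\|\Theta\|_\infty\le2e^{8/\tau}M$ and $\|\Theta\|_{L^2(\mu)}\le2e^{8/\tau}E$.

By \eqref{large} with $d=m-2$, the set $S=\{\Theta\le\eta^{-1/2}\|\Theta\|_{L^2(\mu)}\}$ has
$\HH^s_\infty(S)\ge\kappa$ for a fixed $s>m-2$. Slicing a cover of $S\times[0,\frac12]$ at
height $t$ and integrating in $t$ shows that
$\HH^{s+1}_\infty(S\times[0,\frac12])\ge\kappa/4$. Lemma~\ref{global} therefore gives, for a
fixed $\gamma'\in(0,1)$,
\[
\|w(\tau)\|_2\le\|f\|_2\le e^{C/\tau}I(\tau)^{\gamma'/2}\|u_0\|_2^{1-\gamma'} .
\]
Lemma~\ref{tele}(ii) finishes the proof.
\end{proof}

The one-scale inequality in \cite[Theorem 4.2]{Muk} needs $\lambda R\lesssim1$, and nodal
hypersurfaces show that this is necessary under its capacity hypothesis. Above
dimension $m-1$ the restriction disappears. For sets of positive volume, see
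\cite{DLR}.

\begin{proposition}[One scale, all energies]\label{thick}
Let $s>m-1$. There are $r_*,C>0$ with the following property. Let $R\le r_*$ and
$0<\kappa\le1$, and let $\{x_j\}$ be a maximal $R$-separated set. Let $\nu_j$ be
probability measures on $B(x_j,R)$ with $\nu_j(B(y,r))\le\kappa^{-1}(r/R)^s$ for all $y$
and $r$. Then, for all $\lambda\ge1$ and $f\in V_\lambda$,
\[
\|f\|_2^2\le(C/\kappa)^{C(1+R\lambda)}R^m\sum_j\int f^2\,d\nu_j .
\]
\end{proposition}

\begin{proof}
Let $u$ be the harmonic extension. Let $\alpha_j$ and $\beta_j$ be the suprema of
$|\nabla u|^2$ on the balls of radii $2R$ and $R$ about $(x_j,0)$. By \eqref{int},
\eqref{growth} and bounded overlap, $R^m\sum\alpha_j\le Ce^{8R\lambda}\|f\|_2^2$, while
$R^m\sum\beta_j\ge c\|f\|_2^2$. So, for large $C_1$, the indices with
$\alpha_j\le C_1e^{8R\lambda}\beta_j$ carry at least half of $\sum\beta_j$. The set of points
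of $B(x_j,R)$ where $f^2\le2\int f^2d\nu_j$ has $\nu_j$-measure at least $\frac12$, and hence
$s$-content at least $\kappa R^s/2$. For the chosen indices, \eqref{remez} gives
$\beta_j\le(C/\kappa)^{C(1+R\lambda)}\int f^2d\nu_j$. Summing proves the claim.
\end{proof}

\section{Compact sets of critical size}

\subsection{Sampling by small balls}
For $Y\subset X$, let $Y_r$ be the union of the closed balls of radius $r$ centred in
$Y$. In the next estimate, the exponent is proportional to the mesh $s$ and depends
only logarithmically on $r$.

\begin{proposition}[Sampling estimate]\label{sampling}
There are $R_0,C>0$, depending only on $(X,g)$, with the following property. Let
$R\le R_0$, $0<r\le s\le R/C$ and $a\ge C$. Suppose that each point of $B(x_0,R)$ is
within distance $s$ of a finite set $Y$. If the harmonic extension $u$ of
$f\in V_\lambda$ satisfies $|\nabla u|\le e^a|f(x_0)|$ on $X\times[-1,1]$, then
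\[
|f(x_0)|\le a^m\exp\Bigl(C\frac{as}R\log\frac{2s}r\Bigr)\sup_{Y_r}|f| .
\]
\end{proposition}

\begin{proof}
Use normal coordinates at $x_0$, dilate $(x,t)$ by $1/R$, and write $s,r$ for $s/R,r/R$.
Let $B'$ denote discs in $\{t=0\}$. We may assume that $f(x_0)\ne0$, and we normalise so
that $f=\partial_tu(\cdot,0)$ and $f(0)=1$ in these coordinates. For small $R_0$, we have
$u\in\UU_\ell(B_1)$ with $\ell$ as small as we wish, and $|u|+|\nabla u|\le4e^a$ on $B_1$.
Each point of $B'(0,\frac12)$ is within $2s$ of a point $y$ with $B'(y,r/2)\subset Y_r$.

We first find a disc on which $f$ is not too small and near which $u$ has controlled
growth. Take $\psi=t-2t^2+|x|^2$, so that $\FF\psi(0)=-2$. Fix $\rho\le\frac13$ as in
Lemma~\ref{carleman}, so small that the $t$-component of $b=A\nabla\psi$ is at least
$\frac12$ on $B_\rho$. In the upper half of $B_\rho$ we have $\psi\ge|x|^2+t^2$. Let
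$\chi\in C_c^\infty(B_\rho)$ equal $1$ on $B_{\rho/2}$. Put $\tau=200a/\rho^2$ and
$w=e^{-\tau\psi}\chi u$. The half-space form of \eqref{carl} gives
\begin{equation}\label{bd}
\|b\cdot\nabla w\|_{L^2(t>0)}^2\le\frac C\tau\int_{B'(0,\rho/8)}e^{-2\tau\psi}f^2\,dx+Ce^{-4a}.
\end{equation}
The vector field $(\eta-t)w^2b$ vanishes at $t=0$ and $t=\eta$. Integrating its divergence
over $\{0<t<\eta\}$ and applying Cauchy--Schwarz gives, for small $\eta$,
\begin{equation}\label{poin}
\|w\|_{L^2(0<t<\eta)}\le C\eta\,\|b\cdot\nabla w\|_{L^2(t>0)} .
\end{equation}

Put $\sigma=\max\{s,1/a\}$, which is small by hypothesis. Let $p$ range over the points
of $(\sigma/\sqrt m)\mathbb Z^m\times\{0\}$ with $|p|\le\rho/4$. Their number $n_0$ is at most
$Ca^m$, and the discs $B'(p,\sigma)$ cover $B'(0,\rho/8)$. Set
\[
G_p=G(p,8\sigma),\qquad F_p=\sup_{B'(p,\sigma)}|f|,\qquad\omega_p=e^{-2\tau\psi(p)}\le1 .
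\]
Since $u$ is odd in $t$, \eqref{int} bounds $G_p^2$ by $C\sigma^{-m-3}$ times the integral of
$u^2$ over the upper half of $B(p,16\sigma)$. These balls have bounded overlap, and
$\tau\psi$ varies by at most $Ca\sigma$ on each of them. Use \eqref{poin} with
$\eta=16\sigma$, then \eqref{bd} and $\tau\sigma\ge a\sigma\ge1$. We obtain
\[
\sum_p\omega_pG_p^2\le e^{C_2a\sigma}\Bigl(\sum_p\omega_pF_p^2+a^{m+1}e^{-4a}\Bigr),
\]
where $C_2$ depends only on $(X,g)$. The term $p=0$ on the left is at least $1$. For
$C_2\sigma\le1$ and large $a$, the last term on the right contributes at most $\frac12$.
Hence
\[
\sum_p\bigl(\omega_pG_p^2+n_0^{-1}\bigr)\le4e^{C_2a\sigma}\sum_p\omega_pF_p^2 .
\]
This inequality holds termwise for at least one $p$. For that $p$,
\begin{equation}\label{good}
G_p\le e^{Ca\sigma}F_p,\qquad F_p\ge a^{-m/2}e^{-Ca\sigma}.
\end{equation}

Let $|f(x_*)|=F_p$ with $x_*$ in the closure of $B'(p,\sigma)$. Choose $y$ with
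$|y-x_*|\le2s$ and $B'(y,r/2)\subset Y_r$. Let $c_1\in(0,1)$ be a small constant. If
$as\le c_1$, then $\sigma=1/a$, and the H\"older bound in \eqref{int} gives
\[
|f(y)-f(x_*)|\le C(s/\sigma)^{1/2}G_p\le\tfrac12F_p .
\]
Thus $|f(y)|\ge ca^{-m/2}\ge a^{-m}$. If $as>c_1$, then $s\le\sigma\le s/c_1$. Apply
\eqref{remez}, with $\delta=1$, to the balls $B(p,4\sigma)\subset B(p,8\sigma)$ and the set
$B'(y,r/2)$. Here $N\le Ca\sigma$ by \eqref{good}, and $\kappa\ge c(r/\sigma)^m$. Therefore
\[
F_p\le(C\sigma/r)^{Ca\sigma}\sup_{Y_r}|f| ,
\]
and the second inequality in \eqref{good} completes the proof.
\end{proof}

\begin{lemma}[Thinning an observation set]\label{thin}
Let $F$ be compact with $\Ex(F)<\infty$, let $O\supset F$ be open, and let $\eps>0$. There
is $C$ such that, for all sufficiently small $r$, some set $Y$ of at most
$C(\log\frac1r)^m$ points satisfies $Y_r\subset O$ and $\Ex(Y_r)\le\Ex(F)+\eps$.
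\end{lemma}

\begin{proof}
Fix $R\le R_0$ such that the closed $2R$-neighbourhood of $F$ lies in $O$. Put
$s=\eta/\log\frac1r$, where $\eta>0$ is chosen below. Let $Y$ be a maximal $s$-separated
subset of the $R$-neighbourhood of $F$. It has at most $Cs^{-m}$ points.

Let $f\in V_\lambda$, and let $x_0$ maximise $|f|$ on $F$. By \eqref{growth},
Proposition~\ref{sampling} applies for small $r$ with $a=C_3\lambda$, where $C_3$ depends on
$\Ex(F)$. Since $2s\le1$, it gives
\[
\sup_F|f|\le(C_3\lambda)^me^{CC_3\eta\lambda/R}\sup_{Y_r}|f| .
\]
Choose $\eta$ so that $CC_3\eta/R\le\eps/2$. The factor on the right is then at most
$e^{\eps\lambda}$ for $\lambda\ge\lambda_0$, where $\lambda_0$ is independent of $r$. On the
finite-dimensional space $V_{\lambda_0}$, the expression $\sup_F|f|$ is a norm, so
$\|\nabla f\|_\infty\le C\sup_F|f|$. Hence
$\sup_{Y}|f|\ge(1-Cs)\sup_F|f|\ge e^{-\eps}\sup_F|f|$ on this space when $r$ is small.
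\end{proof}

\subsection{The critical gauge}

\begin{proof}[Proof of Theorem~\ref{B}]
Assume \eqref{gauge} and fix $\eps>0$. Choose a closed ball $F_0$ and an open set $O_0$
with $F_0\subset O_0\subset\overline{O_0}\subset U$. Then $\Ex(F_0)<\infty$ by
Theorem~\ref{C}(i). If $U=X$, take instead $F_0=O_0=X$, for which $\Ex(F_0)=0$.

Given $F_{j-1}\subset O_{j-1}$, apply Lemma~\ref{thin} with $2^{-j}\eps$. By \eqref{gauge},
the radius $r_j<1/j$ can be chosen so that the resulting set $Y^j$ satisfies
$\#Y^j\,h(3r_j)\le1/j$. Put
\[
F_j=(Y^j)_{r_j},\qquad O_j=O_{j-1}\cap\bigcup_{y\in Y^j}B(y,2r_j),\qquad
K=\bigcap_j\overline{O_j}.
\]
The balls $B(y,3r_j)$, $y\in Y^j$, cover $K$, so $\HH^h(K)=0$. The compact sets
$\overline{O_j}$ decrease and contain $F_j$. Hence, for $f\in V_\lambda$,
\[
\sup_K|f|=\lim_{j\to\infty}\sup_{\overline{O_j}}|f|\ge e^{-(\Ex(F_0)+\eps)\lambda}\|f\|_\infty .
\]
This proves sufficiency and the last assertion.

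For necessity, let $K$ be compact with $\alpha=\Ex(K)<\infty$. We show that every finite
cover of $K$ by balls $B(x_i,r_i)$, with $r_i\le r_0(X,g)$, satisfies
\begin{equation}\label{lower}
\sum_i\bigl(\log\tfrac1{r_i}\bigr)^{-m}\ge c(\alpha+3)^{-m}.
\end{equation}
If \eqref{gauge} fails, then $h(r)\ge c(\log\frac1r)^{-m}$ near $0$, so \eqref{lower} gives
$\HH^h(K)>0$.

Let $f\in V_\lambda$ and $\|f\|_\infty=1$. Suppose that all derivatives of $f$ of order less
than $k$ vanish at $x$; these are at most $k^m$ linear conditions. By \eqref{ext}, the
harmonic extension satisfies $G(z,\rho)=O(\rho^k)$ in normal coordinates at $z=(x,0)$.
Hence $\limsup_{\rho\to0}\log(G(z,2\rho)/G(z,\rho))\ge k\log2$. By \eqref{mono},
\[
\log\frac{G(z,4r)}{G(z,r)}\ge ck-C
\]
for all $r$ below a fixed radius. Iterating and using \eqref{growth}, we find
$k_0,c_1,r_0>0$, depending only on $(X,g)$, such that
\[
\sup_{B(x,r)}|f|\le Ce^{2\lambda}r^{c_1k}\qquad(k\ge k_0,\ r\le r_0).
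\]
Impose these conditions at each $x_i$, with
$k_i=\lceil k_0+(\alpha+3)\lambda/(c_1\log\frac1{r_i})\rceil$. A function $f$ satisfying all
of them has $\sup_K|f|\le Ce^{-(\alpha+1)\lambda}$. For large $\lambda$ this contradicts the
definition of $\alpha$, so $\dim V_\lambda\le\sum_ik_i^m$. Divide by $\lambda^m$ and let
$\lambda\to\infty$. Weyl's law gives \eqref{lower}.
\end{proof}

\subsection{A measure with bounded trace}
We attach small sets of positive capacity to the set just constructed. The
multiscale sum is the device of \cite[Section 4.2]{Muk}, with nets in $K$ replacing
nets in $X$.

\begin{proof}[Proof of Theorem~\ref{A}]
Theorem~\ref{B}, with $h(r)=(\log\frac1r)^{-m-1}$ near $0$, gives a compact set
$K\subset U$ of dimension zero with $\Ex(K)\le\alpha$, where $0<\alpha<\infty$. If $U=X$, we
may prescribe $\alpha$.

By \cite[Lemma 4.10 and Proposition 4.5]{Muk}, there are a compact set
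$K_*\subset B_{1/4}\subset\R^m$ of dimension $m-2$ and a probability measure $\nu$ on $K_*$
such that $\int v^2d\nu\le C\int|\nabla v|^2$ for all $v\in C_c^\infty(B_1)$. Let
$\nu_{y,\rho}$ be its image in $B(y,\rho)\subset X$ under dilation by $\rho$ and normal
coordinates. Inserting a cutoff gives
$\int v^2d\nu_{y,\rho}\le C\rho^{-m}\|v\|_{H^1(X)}^2$.

Put $\rho_k=2^{-k}$, and let $Z_k$ be a maximal $\rho_k$-separated subset of $K$, so that
$\#Z_k\le C\rho_k^{-m}$. With $k_1$ large and $c$ a normalising constant, define
\[
\mu=c\sum_{k\ge k_1}\rho_k^{2m+1}\sum_{y\in Z_k}\nu_{y,\rho_k}.
\]
Then $\int v^2d\mu\le C\sum_k\rho_k\|v\|_{H^1}^2$, so $\mu$ has bounded trace. The copies of
$K_*$ accumulate only on $K$. Together with $K$, they form a compact subset of $U$ of
dimension $m-2$ that contains $\operatorname{supp}\mu$. The support has dimension exactly
$m-2$ by the result quoted in Remark~\ref{sharp}. Moreover,
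\[
\mu(B(x,\rho))\ge c\rho^{2m+1}\qquad(x\in K,\ 0<\rho\le1).
\]

Let $f\in V_\lambda$ and $\|f\|_\infty=1$. There is $x\in K$ with
$|f(x)|\ge e^{-\alpha\lambda}$, and $\|\nabla f\|_\infty\le C\lambda^{m+1}$ by Sobolev
embedding. So $|f|\ge\frac12e^{-\alpha\lambda}$ on $B(x,\rho)$, where
$\rho=c\lambda^{-m-1}e^{-\alpha\lambda}$. It follows that
\[
\int f^2\,d\mu\ge c\rho^{2m+1}e^{-2\alpha\lambda}\ge c_\alpha e^{-(2m+4)\alpha\lambda}.
\]
This is \eqref{spec} with $B=(m+2)\alpha$, and Lemma~\ref{tele}(i) gives \eqref{heat}.
\end{proof}

\begin{remark}[Sharpness]\label{sharp}
Every carrier of a nonzero measure with bounded trace has dimension at least $m-2$
\cite[Proposition 4.23]{Muk}. If a finite measure $\mu$ does not have full support, its
heat observability constant is at least $ce^{c/T}$ for small $T$
\cite[Proposition 4.22]{Muk}. Its spectral constant is at least $ce^{c\lambda}$, as
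observed for open sets in \cite{JL}. Indeed, take $x\notin\operatorname{supp}\mu$, and let
$f$ be the projection onto $V_\lambda$ of the heat kernel $p_{1/\lambda}(x,\cdot)$. Then
$\int_Xf=1$, so $\|f\|_2\ge c$. The Gaussian upper bound, together with the bound
$C\lambda^{m/2}e^{-\lambda/2}$ for the discarded frequencies, gives $|f|\le Ce^{-c\lambda}$
on $\operatorname{supp}\mu$.
\end{remark}

\begin{remark}[Comparison with analytic coefficients]
Theorems~\ref{C} and \ref{D} are sharp in the scale of Hausdorff dimension, but we do not
settle the finer behaviour at the threshold. Logarithmic gauges at dimension $m-1$ were
studied by Huang, Wang and Wang \cite{HWW}. For analytic coefficients, Xie \cite{Xie}
proves the spectral inequality with loss $e^{C\lambda}$ for sets of positive content in
the gauge $r^{m-1}(\log\frac1r)^{-\beta}$, $\beta>1$. The covering in
Proposition~\ref{core} loses a constant factor at each generation and does not reach
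these gauges. Xie's proof uses a linear bound for complex zero sets, and the analogous
bound for nodal sets fails for smooth metrics \cite{OAI}. We do not know whether the
refinement holds in the smooth case. Finally, the necessity part of Theorem~\ref{B}
concerns the spectral inequality; it is not asserted for heat observability.
\end{remark}

\end{document}
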